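\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}

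\title[The Jacobian equation in Sobolev spaces]{Inner perturbations and the prescribed\\ Jacobian equation in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To make an almost incompressible deformation exactly incompressible by a change of variables, one has to solve the Jacobian equation $\det\nabla u=\rho$. We study this equation for data without any differentiability, in every dimension $n\geq2$. We prove that each measurable density on a Lipschitz domain that has mean one and lies between two positive constants is the Jacobian of a homeomorphism which fixes the boundary and belongs, with its inverse, to $W^{1,q}$ for all $q<\infty$. The homeomorphism is close to the identity if the density is close to one in $L^1$. This gives an inner perturbation theorem for Sobolev deformations. Without positivity, solvability fails: there is a continuous function with compact support and zero mean that is not the Jacobian of any map in $W^{1,n}_{\rm loc}$. Hence the question of Coifman, Lions, Meyer and Semmes on the surjectivity of the Jacobian has a negative answer, and Iwaniec's conjecture on its right inverse fails for every exponent.
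\end{abstract}

\maketitle

\section{Introduction}

In the variational analysis of incompressible materials, natural competitors often satisfy the constraint $\det\nabla v=1$ only approximately. Since any violation has infinite energy, they must be corrected, and the correction must be small at the level of gradients.

Conti \& Dolzmann achieved this for membranes and plates by an inner perturbation, that is, by a change of the independent variable \cite{CoD06,CoD09}. Engl \& Kreisbeck \cite{EnK19} transferred the method to strings, where it suffices to move material along one direction of the cross section. This method loses a derivative: \cite[Lemma~2.3]{EnK19} needs deformations of class $C^2$ whose determinants are close to one in $C^1$, and much of the work in that paper goes into producing them. For the difficulties that determinant constraints cause in other constructions, see \cite{CoD15,NPP26}.

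The underlying problem is the prescribed Jacobian equation. For positive data, it was solved in the smooth class by Moser \cite{Mos65}, in H\"older spaces by Dacorogna \& Moser \cite{DaM90}, and for data in $W^{m,p}$ with $mp>n$ by Ye \cite{Ye94}. If the datum only lies between two positive constants, Rivi\`ere \& Ye \cite{RiY96} found H\"older continuous solutions, while Burago \& Kleiner \cite{BuK98} and McMullen \cite{McM98} showed that bi-Lipschitz solutions need not exist. Optimal transport provides solutions without Dirichlet conditions. These are locally in $W^{1,q}$ if the oscillation of the datum is small in terms of $q$ \cite{Caf90}, and in general in $W^{1,1+\delta}$ for a small $\delta>0$ \cite{DFS13,Sch13}. By \cite{Wan95}, no exponent above one works for all such transport maps. For the Jacobian inequality in the plane we refer to \cite{FiK19}, and for obstructions to the Dirichlet problem with unbounded data to \cite{GKL21a}.

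For data of variable sign, Coifman, Lions, Meyer \& Semmes \cite{CLMS93} proved that the Jacobian maps the homogeneous space $\dot W^{1,n}(\R^n;\R^n)$ into the Hardy space $\mathcal H^1(\R^n)$, and asked whether it is onto. Iwaniec \cite{Iwa97} conjectured that it has a continuous right inverse, also as a map from $\dot W^{1,np}$ to $L^p$ for $1<p<\infty$. Every datum is known to be an infinite sum of Jacobians \cite{CLMS93,Hyt21}. Lindberg \cite{Lin17} disproved surjectivity for the inhomogeneous Sobolev spaces, whose scaling is different. Guerra, Koch \& Lindberg studied solutions of least energy and showed that surjectivity is equivalent to an a priori estimate \cite{GKL21b,GKL23}.

\subsection{Problem formulation}
Let $n\geq2$, let $\Omega\subset\R^n$ be a bounded Lipschitz domain, and let $v$ be a deformation of $\Omega$ with $\rho=\det\nabla v$. The perturbed deformation $v\circ\Phi$ is incompressible exactly when
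\begin{equation}\label{eq:pull}
\Phi^*\rho:=(\rho\circ\Phi)\det\nabla\Phi=1,
\end{equation}
that is, when $u=\Phi^{-1}$ solves $\det\nabla u=\rho$. If $v$ is merely Lipschitz, then $\rho$ is merely bounded. This leads to two questions.
\begin{itemize}
\item[(Q1)] If $\rho$ has mean one and lies between two positive constants, does $\det\nabla u=\rho$ have a solution in $W^{1,q}$ for large $q$, with $u=\id$ on $\partial\Omega$?
\item[(Q2)] Is every $f\in\mathcal H^1(\R^n)$ the Jacobian of a map in $\dot W^{1,n}$, and every $f\in L^p(\R^n)$, $1<p<\infty$, the Jacobian of a map in $\dot W^{1,np}$?
\end{itemize}
The first is the case of bounded data in the regularity problem of \cite{Ye94,RiY96}, and the second is the problem of \cite{CLMS93,Iwa97}. We are not aware of an earlier answer to either.

\subsection{Statement of the main results}
The answer to (Q1) is positive. Theorem~\ref{thm:pos} provides a homeomorphism $u$ of $\overline\Omega$ with
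\[
\det\nabla u=\rho\ \text{ a.e.},\qquad u=\id\ \text{ on }\partial\Omega,\qquad u,\,u^{-1}\in\bigcap_{q<\infty}W^{1,q}(\Omega;\R^n),
\]
however large the oscillation of $\rho$ is. By \cite{BuK98,McM98}, the exponent $q=\infty$ cannot be included. Moreover, $u$ can be taken close to the identity in each $W^{1,q}$ when $\rho$ is close to one in $L^1$. Consequently, deformations whose determinants stay between two positive constants and tend to one in measure can be made incompressible without changing their boundary values or their limiting energy (Corollary~\ref{cor:inner}). The correction is also available uniformly on thin rods (Remark~\ref{rem:rods}).

The answer to (Q2) is negative for all $n$ and $p$. Theorem~\ref{thm:neg} gives a single function $f\in C_c(\R^n)$ with zero mean for which $\det\nabla u=f$ has no $W^{1,n}$ solution in any neighbourhood of the origin.

\subsection{Approach and techniques}
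As in \cite{CoD06,EnK19}, our basic correction moves material in one direction. Writing $x=(t,y)$, the map $(t+a(x),y)$ has Jacobian $1+\partial_ta$. Solving $\partial_ta=f$ loses a derivative if $f$ has fine layers parallel to the $t$-axis. The main new step, Proposition~\ref{prop:prec}, shows that a volume-preserving map which is Lipschitz close to the identity can remove this alignment up to a uniformly small error. The map makes the $t$-lines oscillate inside thin tubes that cover the remaining error. Under iteration, the $L^1$ norm of this error decays geometrically, whereas the Lipschitz constants grow only polynomially.

The analysis of one tube uses the Fourier splitting behind the velocity averaging lemmas \cite{GLPS88}, and Lipschitz truncation \cite{AcF88,DMS08}. Iterating approximate solutions with large but controlled norms is similar in spirit to \cite{BoB03}. The passage from cubes to domains follows Moser's patching argument \cite{Mos65}.

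For Theorem~\ref{thm:neg}, we show that an isolated bump in the Jacobian, placed on a background of rank $n-1$, costs an amount of energy that does not depend on its height. We then add such bumps on finer and finer scales, with increasing heights. Accumulating a fixed gain over scales is the strategy of \cite{BuK98,McM98}, although the gain has a different origin here.

\section{Preliminaries}

\subsection{Notation}
We set $d=n-1$ and write $x=(t,y)\in\R\times\R^d$. Matrices carry the Frobenius norm. We let $Q_r=(-r,r)^n$, and $B_r$ is the ball of radius $r$ about the origin. For a box $T$, the concentric box dilated by $s$ is $sT$. The pull-back $\Phi^*\rho$ is defined in \eqref{eq:pull}, so that $(\Phi\circ\Psi)^*=\Psi^*\Phi^*$. Unless stated otherwise, the constants $c,C>0$ depend only on $n$, and so does the small constant $\eta_0>0$.

\subsection{Admissible densities and changes of variables}
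Let $\Omega\subset\R^n$ be open and bounded. For $\Lambda\geq1$, put
\[
\Dcal_\Lambda(\Omega)=\Big\{\rho\in L^\infty(\Omega):\ \Lambda^{-1}\leq\rho\leq\Lambda,\ \fint_\Omega\rho\dd x=1\Big\}.
\]
Let $\Gcal(\Omega)$ consist of the homeomorphisms $\Phi$ of $\R^n$ such that $\Phi=\id$ outside $\Omega$, both $\Phi$ and $\Phi^{-1}$ are in $W^{1,q}_{\rm loc}$ for all $q<\infty$, and $\det\nabla\Phi$ lies between two positive constants. We measure their distance from the identity by
\[
[\Phi]_q=[\Phi]_{q,\Omega}=\max_\pm\Big(\fint_\Omega|\nabla(\Phi^{\pm1})-I|^q\dd x\Big)^{1/q}.
\]

\begin{lemma}\label{lem:group}
a) The set $\Gcal(\Omega)$ is a group. If $\Omega$ is Lipschitz, $\Phi\in\Gcal(\Omega)$ and $v\in W^{1,s}(\Omega)$, then $v\circ\Phi\in W^{1,r}(\Omega)$ for $1\leq r<s$, the chain rule holds, and $v\circ\Phi$ has the same trace as $v$.

b) Let $\Phi_0,\dots,\Phi_j\in\Gcal(\Omega)$, and suppose that all compositions of consecutive ones have Jacobians in $[\Lambda^{-1},\Lambda]$. If $\sum_i1/q_i\leq1/q\leq1$, then
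\begin{equation}\label{eq:prod}
[\Phi_0\circ\dots\circ\Phi_j]_q\leq\prod_{i=0}^j\big(1+\Lambda[\Phi_i]_{q_i}\big)-1.
\end{equation}

c) If $a\in\bigcap_{q<\infty}W^{1,q}(\R^n)$ vanishes outside $\Omega$ and $|\partial_ta|\leq\frac12$, then $G(t,y)=(t+a(t,y),y)$ lies in $\Gcal(\Omega)$, and $[G]_q\leq3(\fint_\Omega|\nabla a|^q\dd x)^{1/q}$.

d) Let $U_i\subset\Omega$ be disjoint open sets. If $\Phi_i\in\Gcal(U_i)$ have uniform Jacobian bounds and $\sup_i[\Phi_i]_{q,U_i}<\infty$ for each $q$, then these maps glue to an element of $\Gcal(\Omega)$.
\end{lemma}

\begin{proof}
Homeomorphisms in $W^{1,q}$ with $q>n$ are differentiable a.e., preserve null sets and obey the change of variables formula \cite{MaM73}. Thus composition with $\Phi$ is bounded on every $L^s$. Part a) follows by H\"older's inequality and smooth approximation of $v$. For b), expand the product of the matrices $I+(\nabla\Phi_i-I)$ and apply H\"older's inequality to each term; the inverse is treated alike.

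In c), $G$ is continuous and maps each $t$-line bijectively to itself, so it is a homeomorphism. For smooth $a$ we have $|\nabla G^{-1}-I|\leq2|\nabla a|\circ G^{-1}$, and the general case follows by mollification. In d), the series $\sum_i(\Phi_i^{\pm1}-\id)$ converge in every $W^{1,q}$.
\end{proof}

\subsection{Technical tools}
We start with two known results.

\begin{lemma}[Divergence equation]\label{lem:bog}
Let $\Omega$ be a bounded Lipschitz domain. For each $f\in L^\infty(\Omega)$ with zero mean there is a field $w$ with $\dv w=f$ such that, for all $1<s<\infty$,
\[
w\in W^{1,s}_0(\Omega;\R^n),\qquad\|\nabla w\|_{L^s}\leq C_{s,\Omega}\|f\|_{L^s},\qquad|w|\leq C_\Omega\|f\|_{L^\infty}\dist(\cdot,\partial\Omega).
\]
\end{lemma}

This is Bogovski\u\i's solution, see \cite[Section~III.3]{Gal11}. The pointwise bound can be read off the construction, which splits $f$ into finitely many bounded pieces of zero mean on subdomains that are star-shaped with respect to a ball. On such a subdomain, the kernel is at most $C|x-z|^{1-n}$. It vanishes unless $x$ lies on a segment from $z$ to a fixed compact subset of the ball, and this forces $|x-z|\leq C\dist(x,\partial\Omega)$.

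\begin{lemma}[Lipschitz truncation]\label{lem:trunc}
Let $U\subset\R^n$ be an open box, $1<s<\infty$, $w\in W^{1,s}_0(U;\R^m)$ and $\lambda>0$. There is a $\lambda$-Lipschitz map $\bar w$ on $\R^n$ that vanishes outside $U$ and satisfies
\[
|\{\bar w\neq w\}|\leq C_{n,m,s}\,\lambda^{-s}\int_U|\nabla w|^s\dd x.
\]
\end{lemma}

See \cite{AcF88,DMS08}. The constant does not depend on the shape of $U$, because at least half of each ball centred on $\partial U$ lies outside $U$.

Next we describe the effect of oscillations in a long tube. Fix $\beta\in C^2(\R;[0,1])$ with $\beta=1$ on $[-\frac34,\frac34]$, $\beta=0$ outside $(-1,1)$, and $\beta(s)\geq c(1-|s|)^3$ on $(-1,1)$. Fix also a smooth radial probability density $\hat\mu$ supported in the unit ball of $\R^d\times\R^d$, and let $\mu$ be its first marginal. For $\ell\geq1$, set
\[
T_\ell=(-\ell,\ell)\times(-1,1)^d,\qquad\beta_\ell(t)=\beta(t/\ell),\qquad\chi(y)=\prod_{i=1}^d\beta(y_i).
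\]
For $0<\eta\leq\eta_0$, define
\begin{equation}\label{eq:K}
Kh(t,y)=\int_{\R^d}h\big(t,y+\eta\beta_\ell(t)\chi(y)z\big)\big(1+\eta\beta_\ell(t)\nabla\chi(y)\cdot z\big)\mu(z)\dd z.
\end{equation}
This operator is an average of pull-backs by diffeomorphisms of $T_\ell$, and $K1=1$ because $\mu$ is even. Hence $K$ is a contraction on both $L^1(T_\ell)$ and $L^\infty(T_\ell)$. The following lemma is proved in the appendix.

\begin{lemma}[Averaging along oscillating lines]\label{lem:avg}
There is $N_0=N_0(n)$ with the following property. Let $0<\theta\leq\eta\leq\eta_0$ and $\ell\geq\theta^{-N_0}$, and let $f$ be measurable on $T_\ell$ with $|f|\leq1$. Then there are a curve $Z\in C_c^\infty((-\ell,\ell);\R^d)$ with $\|Z\|_{C^2}\leq C\eta$ and a $\theta^{-N_0}$-Lipschitz function $b$ vanishing outside $T_\ell$ such that
\[
\fint_{T_\ell}|X^*f-Kf-\partial_tb|\dd x\leq C\theta,\qquad\text{where }X(t,y)=\big(t,y+\chi(y)Z'(t)\big).
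\]
\end{lemma}

We use it to improve decompositions $f=\partial_ta+s+g$ in which $s$ is uniformly small and $g$ is small in $L^1$.

\begin{lemma}[Improvement in one tube]\label{lem:tube}
There is $N_1=N_1(n)\geq1$ with the following property. Let $0<\eta\leq\eta_0$ and $\ell\geq\eta^{-N_1}$, and let $T=x_0+rT_\ell$. Suppose that $f=\partial_ta+s+g$ on $T$, where $a$ is Lipschitz and
\[
|f|\leq1,\qquad|s|\leq1,\qquad|\nabla_ya|\leq\ell,\qquad|g|\leq\ell,\qquad\fint_{\frac12T}|g|\dd x=\eta^{n+1}.
\]
Then there are a volume-preserving $C^1$ diffeomorphism $R\in\Gcal(T)$ with $|\nabla R-I|\leq C\eta$ and a decomposition $f\circ R=\partial_t\tilde a+\tilde s+\tilde g$ on $T$ such that $\tilde a$ is Lipschitz, $\tilde a=a$ on $\partial T$, and
\begin{gather*}
|\tilde s|\leq\|s\|_{L^\infty}+C\eta,\qquad|\nabla_y\tilde a|\leq(1+C\eta)\ell,\qquad|\tilde g|\leq(1+C\eta)\ell,\\
\int_T|\tilde g|\dd x\leq\int_T|g|\dd x-\frac12\int_{\frac12T}|g|\dd x.
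\end{gather*}
\end{lemma}

\begin{proof}
After replacing $a$ by $r^{-1}a(x_0+r\,\cdot)$ and rescaling the other functions, we may take $T=T_\ell$. Let $g_0=g\mathbf 1_{\frac12T}$ and $g_1=g-g_0$.

\step{Step 1: Averaging $a$.} We differentiate \eqref{eq:K} with $h=a$. When the derivative falls on the Jacobian factor, we may subtract $a(t,y)$ from the first factor, since $\int z\mu\dd z=0$; the difference is at most $\eta\ell$. Using $|\beta_\ell'|\leq C/\ell$, we obtain
\[
|\partial_tKa-K\partial_ta|\leq C\eta,\qquad|\nabla_yKa|\leq(1+C\eta)\ell.
\]
Moreover, $Ka=a$ on $\partial T$.

\step{Step 2: Spreading $g_0$.} As $\beta_\ell\chi=1$ on $\frac34T$, the function $Kg_0$ is the convolution in $y$ of $g_0$ with $\eta^{-d}\mu(\cdot/\eta)$, and it vanishes outside $\frac34T$. Put
\[
m(y)=\fint_{-\ell}^{\ell}Kg_0(t,y)\dd t,\qquad a_0(t,y)=\int_{-\ell}^t\big(Kg_0(t',y)-m(y)\big)\dd t'.
\]
Then $Kg_0=\partial_ta_0+m$, and $a_0$ is Lipschitz and vanishes on $\partial T$. From $\|g_0\|_{L^1}\leq C\eta^{d+2}\ell$ we get $|m|\leq C\eta$ and $|\nabla_ya_0|\leq C\eta\ell$.

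\step{Step 3: Oscillation.} Apply Lemma~\ref{lem:avg} with $\theta=c\eta^{n+1}$. For small $c$ and large $N_1$, this gives $X^*f=Kf+\partial_tb+e$ with
\[
|\nabla b|\leq\eta\ell,\qquad|e|\leq3+\theta^{-N_0}\leq\eta\ell,\qquad\|e\|_{L^1}\leq\tfrac12\|g_0\|_{L^1}.
\]
Thus $X^*f=\partial_ta'+s'+g'$, where
\[
a'=Ka+a_0+b,\qquad s'=Ks+m+(K\partial_ta-\partial_tKa),\qquad g'=Kg_1+e.
\]
Since $K$ is a contraction on $L^1$ and $L^\infty$, these functions have all the properties claimed for $\tilde a,\tilde s,\tilde g$. The decomposition itself then shows that $|\partial_ta'|\leq C\ell$.

\step{Step 4: Restoring the volume.} Let $S(t,y)=(t+\nabla\chi(y)\cdot Z(t),y)$. Both $S$ and $X$ equal the identity outside $T$, their gradients differ from $I$ by at most $C\eta$, and
\[
\det\nabla S=1+\nabla\chi\cdot Z'=\det\nabla X.
\]
Hence $R=X\circ S^{-1}$ preserves volume, and $f\circ R=(S^{-1})^*X^*f$. Because $S$ preserves the $t$-lines, $(S^{-1})^*\partial_ta'=\partial_t(a'\circ S^{-1})$. We take $\tilde a=a'\circ S^{-1}$, $\tilde s=(S^{-1})^*s'$ and $\tilde g=(S^{-1})^*g'$. This pull-back preserves $L^1$ norms and increases $L^\infty$ norms by a factor of at most $1+C\eta$. Finally, $|\nabla_y\tilde a|\leq\|\nabla_ya'\|_{L^\infty}+C\eta\|\partial_ta'\|_{L^\infty}$.
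\end{proof}

The next result is the core of the existence proof.

\begin{proposition}[Integration in one direction without loss of derivatives]\label{prop:prec}
There is $N=N(n)\geq1$ with the following property. Let $0<\eta\leq\eta_0$, and let $f$ have compact support in $\R^n$, with $\|f\|_{L^\infty}\leq1$ and $\|f\|_{L^1}\leq1$. Then there are a volume-preserving bi-Lipschitz map $\Theta$ of $\R^n$ and a function $a\in\bigcap_{q<\infty}W^{1,q}(\R^n)$ such that
\[
|f\circ\Theta-\partial_ta|\leq C\eta,\qquad|\nabla\Theta-I|\leq C\eta,\qquad\|\nabla a\|_{L^q}\leq(q/\eta)^N\quad\text{for }1\leq q<\infty.
\]
Both $a$ and $\Theta-\id$ vanish at all points whose distance from the support of $f$ exceeds $\eta^{-N}\|f\|_{L^1}^{1/n}$.
\end{proposition}

\begin{proof}
For $k\geq1$, let
\[
\eta_k=\eta/k^2,\qquad\delta_k=\eta_k^{n+1},\qquad\ell_k=\eta_k^{-N_1},\qquad\vartheta=1-\tfrac14\,10^{-n}.
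\]
Note that $\ell_{k+1}\geq(1+2/k)\ell_k\geq(1+C\eta_k)\ell_k$ if $\eta_0$ is small. We construct functions $f_k=\partial_ta_k+s_k+g_k$ with $|f_k|\leq1$, with $a_k$ Lipschitz, and with
\begin{equation}\label{eq:ind}
|s_k|\leq C\sum_{j<k}\eta_j,\qquad|\nabla_ya_k|\leq\ell_k,\qquad|g_k|\leq\ell_k,\qquad\|g_k\|_{L^1}\leq\vartheta^{k-1}\|f\|_{L^1}.
\end{equation}
We begin with $f_1=g_1=f$ and $a_1=s_1=0$.

\step{Step 1: Covering the error.} Suppose \eqref{eq:ind} holds. Let $g=g_k\mathbf 1_{\{|g_k|>\delta_k\}}$ and $s=s_k+g_k-g$, so that $|s|\leq\|s_k\|_{L^\infty}+\delta_k\leq1$. The tubes $x+rT_{\ell_k}$ are the balls of a norm. For a.e.\ $x$ with $g(x)\neq0$, the average of $|g|$ over such a tube exceeds $\delta_k$ for small $r$, and it tends to zero as $r\to\infty$. Let $r_x$ be the largest radius at which it equals $\delta_k$.

Vitali's lemma selects disjoint tubes $T^i=x_i+2r_{x_i}T_{\ell_k}$ such that the $5T^i$ cover almost all of $\{g\neq0\}$. By the maximality of the radii,
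\[
\|g\|_{L^1}\leq\sum_i\delta_k|5T^i|=10^n\sum_i\int_{\frac12T^i}|g|\dd x.
\]
We keep finitely many tubes that account for at least half of the last sum, and call their union $H_k$. Since $\delta_k\sum_i|\frac12T^i|\leq\|g\|_{L^1}$,
\begin{equation}\label{eq:Hk}
|H_k|\leq2^n\delta_k^{-1}\vartheta^{k-1}\|f\|_{L^1},\qquad\diam T^i\leq C\ell_k\big(\delta_k^{-1}\vartheta^{k-1}\|f\|_{L^1}\big)^{1/n}.
\end{equation}

\step{Step 2: Induction.} Apply Lemma~\ref{lem:tube} with $\eta_k$ and $\ell_k$ to $f_k=\partial_ta_k+s+g$ in each of these tubes, and change nothing elsewhere. We obtain a volume-preserving $R_k\in\Gcal(H_k)$ with $|\nabla R_k-I|\leq C\eta_k$, and a decomposition of $f_{k+1}=f_k\circ R_k$ that satisfies \eqref{eq:ind} for $k+1$. Outside $H_k$ we have $a_{k+1}=a_k$ and $|g_{k+1}|\leq|g_k|$.

\step{Step 3: Passage to the limit.} Each tube of $H_k$ is centred in the support of $g_k$. Summing the diameters in \eqref{eq:Hk} over $k$, we see that all $H_k$ lie within distance $\eta^{-N}\|f\|_{L^1}^{1/n}$ of the support of $f$, provided $N$ is large. By \eqref{eq:ind} and the decomposition, $|\nabla a_k|\leq C\ell_k$. Therefore
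\[
\sum_k\|\nabla a_{k+1}-\nabla a_k\|_{L^q}\leq C\sum_k\ell_{k+1}|H_k|^{1/q}\leq C\sum_k(k/\eta)^C\vartheta^{(k-1)/q}\leq(q/\eta)^N,
\]
and $a_k$ converges in every $W^{1,q}$ to a function $a$ with the stated bound.

The maps $\Theta_k=R_1\circ\dots\circ R_k$ satisfy $|\nabla\Theta_k-I|\leq\prod_j(1+C\eta_j)-1\leq C\eta$. By \eqref{eq:Hk}, they converge uniformly, and their limit $\Theta$ is bi-Lipschitz and volume-preserving. It agrees with $\Theta_k$ outside $\bigcup_{j>k}H_j$, a set whose measure tends to zero. Hence $f_k\to f\circ\Theta$ in $L^1$. As $g_k\to0$ in $L^1$, the function $f\circ\Theta-\partial_ta$ is the $L^1$ limit of $s_k$, and so it is bounded by $C\eta$.
\end{proof}

\section{The regime of positive densities}

The first main result solves \eqref{eq:pull}, and so also $\det\nabla u=\rho$ with $u=\Phi^{-1}$.

\begin{theorem}\label{thm:pos}
Let $n\geq2$, let $\Omega\subset\R^n$ be a bounded Lipschitz domain, and let $\Lambda\geq1$. For every $\rho\in\Dcal_\Lambda(\Omega)$ there is $\Phi\in\Gcal(\Omega)$ such that
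\[
\Phi^*\rho=1\ \text{ a.e.\ in }\Omega\qquad\text{and}\qquad[\Phi]_q\leq C(q,\Lambda,\Omega)\ \text{ for all }q<\infty.
\]
If $\rho_k\in\Dcal_\Lambda(\Omega)$ and $\rho_k\to1$ in $L^1(\Omega)$, the corresponding maps can be chosen so that $[\Phi_k]_q\to0$ for all $q<\infty$.
\end{theorem}

\begin{proof}
Set $\gamma=1/(2N+2)$, with $N$ from Proposition~\ref{prop:prec}.

\step{Part I: Small data in a cube.} We show that there is $\eps_0=\eps_0(n)>0$ with the following property. If $f$ has zero mean, vanishes outside a cube $Q$ and satisfies $|f|\leq\eps\leq\eps_0$, then there is
\begin{equation}\label{eq:local}
\Phi\in\Gcal(2Q)\quad\text{with}\quad\Phi^*(1+f)=1\quad\text{and}\quad[\Phi]_{q,2Q}\leq C_q\eps^\gamma\ \text{ for all }q<\infty.
\end{equation}
By scaling, it suffices to treat $Q=Q_1$.

\step{Step 1: Confining the error to a small set.} Suppose more generally that $f$ vanishes outside $Q_r$, where $1\leq r\leq2$. Put $\lambda=\eps^{-\gamma}$ and $s=n(2N+2)$. Solve $\dv w=f$ in $Q_r$ by Lemma~\ref{lem:bog}. Lemma~\ref{lem:trunc} gives a $\lambda\eps$-Lipschitz field $\bar w$ that vanishes outside $Q_r$ and satisfies $|\{\bar w\neq w\}|\leq C\lambda^{-s}$.

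The map $P=\id+\bar w$ is bi-Lipschitz, and $|\det\nabla P-1-\dv\bar w|\leq C\lambda^2\eps^2$. Since $\dv\bar w=f$ a.e.\ on $\{\bar w=w\}$, we can write
\[
(P^{-1})^*(1+f)=\frac{1+f}{\det\nabla P}\circ P^{-1}=1+f^\flat+f^\sharp,
\]
where both functions vanish outside $Q_r$ and
\[
|f^\flat|\leq C\lambda^2\eps^2,\qquad|f^\sharp|\leq C\lambda\eps,\qquad|\{f^\sharp\neq0\}|\leq C\lambda^{-s}.
\]

\step{Step 2: Halving the error.} Apply Proposition~\ref{prop:prec} to $f^\sharp/(C\lambda\eps)$ with $\eta=\lambda^{-2}$, and multiply the resulting function by $C\lambda\eps$. As $\eps=\lambda^{-2N-2}$, this yields $\Theta$ and $a$ with
\[
|f^\sharp\circ\Theta-\partial_ta|\leq C\eps/\lambda,\qquad|\nabla\Theta-I|\leq C\lambda^{-2},\qquad\|\nabla a\|_{L^q}\leq Cq^N/\lambda.
\]
Their supports extend beyond $Q_r$ by at most $C\lambda^{2N-s/n}=C\lambda^{-2}<\eps^\gamma$. Also $|\partial_ta|\leq C\lambda\eps\leq\frac12$, so Lemma~\ref{lem:group}\,c) applies to $G(t,y)=(t+a,y)$. The map $\Phi=P^{-1}\circ\Theta\circ G^{-1}$ satisfies
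\[
\Phi^*(1+f)=\frac{1+f^\flat\circ\Theta+f^\sharp\circ\Theta}{1+\partial_ta}\circ G^{-1}.
\]
For small $\eps_0$, we conclude that
\begin{equation}\label{eq:half}
\Phi\in\Gcal(Q_{r+\eps^\gamma}),\qquad[\Phi]_q\leq Cq^N\eps^\gamma,\qquad|\Phi^*(1+f)-1|\leq C\eps(\lambda^2\eps+\lambda^{-1})\leq\frac\eps2.
\end{equation}
The new error has zero mean and vanishes outside $Q_{r+\eps^\gamma}$.

\step{Step 3: Iteration.} Starting from $\rho_0=1+f$, we apply \eqref{eq:half} with $2^{-j}\eps$ in place of $\eps$. This gives maps $\Phi_j$ and densities $\rho_{j+1}=\Phi_j^*\rho_j$ with $|\rho_j-1|\leq2^{-j}\eps$. All $\Phi_j$ lie in $\Gcal(Q_2)$ if $\sum_j(2^{-j}\eps_0)^\gamma\leq1$.

The composition $\Phi_i\circ\dots\circ\Phi_j$ pulls $\rho_i$ back to $\rho_{j+1}$, so its Jacobian lies in $[\frac13,3]$. For $\Psi_j=\Phi_0\circ\dots\circ\Phi_j$, the estimate \eqref{eq:prod} with $q_i=2(i+1)^2q$ gives
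\[
[\Psi_j]_{q,Q_2}\leq\prod_{i\geq0}\big(1+Cq^N(i+1)^{2N}2^{-\gamma i}\eps^\gamma\big)-1\leq C_q\eps^\gamma.
\]
Along a subsequence, $\Psi_j$ and $\Psi_j^{-1}$ converge uniformly, and weakly in every $W^{1,q}$, to mutually inverse maps $\Phi$ and $u$. Since
\[
\det\nabla\Psi_j^{-1}=\rho_0/(\rho_{j+1}\circ\Psi_j^{-1})\to\rho_0\quad\text{in }L^\infty,
\]
the weak continuity of determinants yields $\det\nabla u=\rho_0$. This proves \eqref{eq:local}.

\step{Part II: General data.} From now on, constants may depend on $\Omega$.

\step{Step 4: Small data in $\Omega$.} Take a Whitney cover of $\Omega$ by cubes $Q^i$ with $4Q^i\subset\Omega$ and with $\diam Q^i$ comparable to $\dist(4Q^i,\partial\Omega)$. Each $4Q^i$ meets boundedly many others, all of comparable size. We can therefore colour the cubes with finitely many colours $1,\dots,m$ so that the $4Q^i$ of any one colour are disjoint. Let $(\zeta_i)$ be a subordinate partition of unity with $|\nabla\zeta_i|\leq C/\diam Q^i$.

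Let $f$ have zero mean and $|f|\leq\eps_1$, where $\eps_1=\eps_1(\Omega)$ is small. With $w$ from Lemma~\ref{lem:bog}, set
\begin{equation}\label{eq:fi}
f_i=\dv(\zeta_iw)=\zeta_if+\nabla\zeta_i\cdot w.
\end{equation}
Then $f=\sum_if_i$, and each $f_i$ has zero mean, vanishes outside $Q^i$ and satisfies $|f_i|\leq C\eps_1$.

We remove one colour at a time. Suppose that after $l<m$ rounds the density is $1+\sum f_i^{(l)}$, where the sum runs over the colours greater than $l$. Suppose also that each $f_i^{(l)}$ has zero mean, vanishes outside $(1+l/m)Q^i$, and is bounded by $2^l\|f_i\|_{L^\infty}$.

Apply \eqref{eq:local} to $f_i^{(l)}$ in $2Q^i$ for all cubes of colour $l+1$. By Lemma~\ref{lem:group}\,d), the resulting maps glue to $\Phi^{(l)}\in\Gcal(\Omega)$, whose Jacobian lies in $[\frac12,2]$, and
\begin{equation}\label{eq:colour}
[\Phi^{(l)}]_q^q\leq C_q\sum_i|Q^i|\,\|f_i\|_{L^\infty}^{\gamma q}.
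\end{equation}
Pulling back by $\Phi^{(l)}$ removes the terms of colour $l+1$ and replaces the others by $f_i^{(l+1)}=(\Phi^{(l)})^*f_i^{(l)}$. By Morrey's inequality and the comparability of neighbouring cubes, $\Phi^{(l)}$ and its inverse move the points of any $2Q^i$ by at most $C\eps_1^\gamma\diam Q^i$. So the induction hypothesis is reproduced when $\eps_1$ is small. After $m$ rounds, $\Phi=\Phi^{(0)}\circ\dots\circ\Phi^{(m-1)}$ satisfies $\Phi^*(1+f)=1$, and $[\Phi]_q\leq C_q$ by \eqref{eq:prod}.

\step{Step 5: Large data.} Let $\rho\in\Dcal_\Lambda(\Omega)$, fix an integer $J\geq\Lambda^2/\eps_1$, and put $\rho^j=1+\frac jJ(\rho-1)$. If $\Psi\in\Gcal(\Omega)$ satisfies $\Psi^*\rho^j=1$, then
\begin{equation}\label{eq:ratio}
\Psi^*\rho^{j+1}=(\rho^{j+1}/\rho^j)\circ\Psi
\end{equation}
has mean one and differs from one by at most $\eps_1$. Step~4 gives $\Phi$ with $(\Psi\circ\Phi)^*\rho^{j+1}=1$. After $J$ steps we reach $\rho^J=\rho$, and \eqref{eq:prod} gives the uniform bounds.

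\step{Part III: Stability.} Assume first that $\rho_k\to1$ in $L^\infty_{\rm loc}(\Omega)$. If the data in Step~4 tend to zero in this sense, they also tend to zero in every $L^s$. Then the fields $w$ tend to zero uniformly, and so does each function $f_i$ in \eqref{eq:fi}. By dominated convergence, the right-hand side of \eqref{eq:colour} tends to zero. Hence the maps of Step~4 converge to the identity in every $[\,\cdot\,]_q$, and in particular uniformly. By induction on $j$, the densities \eqref{eq:ratio} tend to one in $L^\infty_{\rm loc}$, and $[\Phi_k]_q\to0$.

In general, let $\tau_k=\|\rho_k-1\|_{L^1}^{1/2}$, which we may assume positive. Consider the maximal open dyadic cubes $D\subset\Omega$ with $\fint_D|\rho_k-1|\dd x>\tau_k$. Their total measure is at most $\tau_k$. Apply Part~II on each $D$ to $\rho_k/\fint_D\rho_k\in\Dcal_{\Lambda^2}(D)$. The bounds are scale invariant, so the maps glue to $\Phi_k'\in\Gcal(\Omega)$ with $[\Phi_k']_q^q\leq C_{q,\Lambda}\tau_k$.

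The density $\rho_k'=(\Phi_k')^*\rho_k\in\Dcal_\Lambda(\Omega)$ equals $\fint_D\rho_k$ on each $D$, and equals $\rho_k$ elsewhere. Thus $|\rho_k'-1|\leq2^n\tau_k$ a.e., except on those $D$ whose parent is not contained in $\Omega$. These lie within distance $C\tau_k^{1/n}$ of $\partial\Omega$. So $\rho_k'\to1$ in $L^\infty_{\rm loc}$, and the first case applies.
\end{proof}

As a consequence, inner perturbations require no control of second derivatives.

\begin{corollary}[Inner perturbation]\label{cor:inner}
Let $\Omega$ be a bounded Lipschitz domain and $1\leq p<s<\infty$. Let $(v_k)_k$ be bounded in $W^{1,s}(\Omega;\R^n)$, with $\det\nabla v_k\in\Dcal_\Lambda(\Omega)$ and $\det\nabla v_k\to1$ in measure. Then there are $\Phi_k\in\Gcal(\Omega)$ such that $u_k=v_k\circ\Phi_k$ satisfies
\[
\det\nabla u_k=1\ \text{ a.e.},\qquad u_k=v_k\ \text{ on }\partial\Omega,\qquad u_k-v_k\rightharpoonup0\ \text{ in }W^{1,p}(\Omega;\R^n).
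\]
For every continuous $W_0:\R^{n\times n}\to\R$ with $|W_0(F)|\leq C(1+|F|^p)$,
\[
\int_\Omega W_0(\nabla u_k)\dd x-\int_\Omega W_0(\nabla v_k)\dd x\to0.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:pos} to $\rho_k=\det\nabla v_k$, and fix $r\in(p,s)$. By Lemma~\ref{lem:group}, $u_k$ has determinant one and the right trace, and
\[
\nabla u_k-\nabla v_k\circ\Phi_k=(\nabla v_k\circ\Phi_k)(\nabla\Phi_k-I)\to0\quad\text{in }L^r.
\]
Both terms on the left are bounded in $L^r$, so $W_0(\nabla u_k)-W_0(\nabla v_k\circ\Phi_k)\to0$ in $L^1$. Now $\int W_0(\nabla v_k\circ\Phi_k)\dd x=\int W_0(\nabla v_k)\rho_k\dd x$, and $\rho_k\to1$ in every $L^q$. This proves the last assertion. Finally, $(v_k)_k$ is precompact in $L^p$, and $\Phi_k\to\id$ uniformly with uniform Jacobian bounds. Hence $u_k-v_k\to0$ in $L^p$, which gives the weak convergence.
\end{proof}

\begin{remark}\label{rem:rods}
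a) The correction is uniform on the thin rods $\Omega_\eps=(0,L)\times\eps\omega$ of \cite{EnK19}, if only the two end faces are kept fixed. Let $\rho_\eps\in\Dcal_\Lambda(\Omega_\eps)$ with $\fint_{\Omega_\eps}|\rho_\eps-1|\dd x\to0$, and fix $q<\infty$. Cut the rod into cells of length between $\eps$ and $2\eps$, and use Theorem~\ref{thm:pos} on $(0,1)\times\omega$ to replace $\rho_\eps$ by its average on each cell. The quantities $[\,\cdot\,]_q$ are bounded on all cells and tend to zero outside a vanishing proportion of them. The new density depends only on $x_1$, so it is removed by a bi-Lipschitz change of that variable. The composition $\Phi_\eps$ satisfies $\Phi_\eps^*\rho_\eps=1$ and $\fint_{\Omega_\eps}|\nabla\Phi_\eps-I|^q\dd x\to0$.

b) Corollary~\ref{cor:inner} loses an arbitrarily small amount of integrability, since $\Phi_k$ need not be Lipschitz. We make no claim for $s=p$.
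\end{remark}

\section{The regime of sign-changing data}

The second main result shows that Theorem~\ref{thm:pos} has no counterpart for data of variable sign, even locally and without boundary conditions.

\begin{theorem}\label{thm:neg}
Let $n\geq2$. There is $f\in C_c(\R^n)$, smooth away from the origin and with $\int f\dd x=0$, such that the equation
\[
\det\nabla u=f\quad\text{a.e.\ in }U
\]
has no solution $u\in W^{1,n}(U;\R^n)$ in any neighbourhood $U$ of the origin.

In particular, the Jacobian does not map $\dot W^{1,n}(\R^n;\R^n)$ onto $\mathcal H^1(\R^n)$, and it does not map $\dot W^{1,np}(\R^n;\R^n)$ onto $L^p(\R^n)$ for any $1<p<\infty$.
\end{theorem}

\begin{remark}
a) The second assertion follows from the first, since $f$ is a multiple of an $\mathcal H^1$ atom and $\dot W^{1,np}\subset W^{1,n}_{\rm loc}$.

b) The exponent $n$ is optimal. On bounded domains, the pointwise equation with bounded data has solutions in $W^{1,q}$ for every $1<q<n$ \cite{KRW15}.

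c) Our two theorems leave open the case of bounded data that are nonnegative but not bounded away from zero.
\end{remark}

Fix a radial function $\psi\in C_c^\infty(B_1)$ with $|\psi|\leq1$, $\int\psi\dd x=0$ and $\int x_n^2\psi\dd x\neq0$. For $\kappa\geq1$, let
\[
\Kcal_\kappa=\{F\in\R^{n\times n}:\ |F|\leq\kappa,\ |\cof F|\geq1/\kappa\}.
\]
The point of the next lemma is that $c_\kappa$ does not depend on the height $\eps$.

\begin{lemma}[Cost of an isolated bump]\label{lem:bump}
For each $\kappa\geq1$ there is $c_\kappa>0$ with the following property. For every $\eps>0$ there are $R\geq1$ and $\eps'\in(0,\eps]$ such that
\[
\int_{Q_R}|\nabla u-F|^n\dd x\geq c_\kappa
\]
whenever $F\in\Kcal_\kappa$ and $u\in W^{1,n}(Q_R;\R^n)$ satisfy $|\det F|\leq\eps'$ and $|\det\nabla u-\eps\psi|\leq\eps'$ a.e. The same then holds for all larger $R$.
\end{lemma}

\begin{proof}
\textit{Step 1: Entire solutions.} Let $F\in\Kcal_\kappa$ with $\det F=0$. Suppose that $u(x)=Fx+\phi(x)$ solves $\det\nabla u=\eps\psi$ in $\R^n$, with $\nabla\phi\in L^n(\R^n)$. We claim that
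\begin{equation}\label{eq:entire}
\int_{\R^n}|\nabla\phi|^n\dd x\geq2c_\kappa
\end{equation}
for some $c_\kappa>0$ independent of $\eps$.

The $n-1$ nonzero singular values of $F$ lie in $[\kappa^{1-n},\kappa]$. We rotate the domain, which preserves $\psi$, and multiply $u$ by a matrix of determinant one whose norm is bounded in terms of $\kappa$. This reduces the claim to $F=\operatorname{diag}(0,1,\dots,1)$. We may also assume that $\int_{B_1}\phi\dd x=0$. Thus $u_1=\phi_1$ and $\hat u:=(u_2,\dots,u_n)=y+(\phi_2,\dots,\phi_n)$.

Fix $H\in C_c^\infty(\R^d)$ such that $h=\partial_{y_d}H$ equals $y_d^2$ for $|y|\leq1$. The map $(u_1,\dots,u_{n-1},H(\hat u))$ has Jacobian $h(\hat u)\det\nabla u=\eps h(\hat u)\psi$. Test this with a cut-off between $B_R$ and $B_{2R}$, and integrate by parts in the last component. With $S_R=\{x\in B_{2R}:H(\hat u(x))\neq0\}$, we get
\begin{equation}\label{eq:parts}
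\eps\Big|\int h(\hat u)\psi\dd x\Big|\leq\frac CR\int_{S_R}|\nabla\phi|(1+|\nabla\phi|)^{n-2}\dd x\leq\frac{C_\phi}R\big(|S_R|^{1-1/n}+|S_R|^{1/n}\big).
\end{equation}

Let $\alpha=n^{-2}$. For large $R$, each point of $S_R$ satisfies $|y|\leq2R^\alpha$ or $|\phi|\geq R^\alpha$. The Sobolev--Poincar\'e inequality, applied on dyadic balls, gives $\|\phi\|_{L^s(B_{2R})}\leq C_{s,\phi}R^{n/s}\log R$ for every $s<\infty$. Taking $s>n/\alpha$, we find $|S_R|\leq CR^{1+d\alpha}$ for large $R$. Since $(1+d\alpha)(1-1/n)<1$, the right-hand side of \eqref{eq:parts} tends to zero. Hence $\int h(\hat u)\psi\dd x=0$, an identity in which $\eps$ no longer appears. It follows that
\[
\Big|\int x_n^2\psi\dd x\Big|=\Big|\int\big(h(y)-h(\hat u)\big)\psi\dd x\Big|\leq C\int_{B_1}|\phi|\dd x\leq C\|\nabla\phi\|_{L^n},
\]
which proves \eqref{eq:entire}.

\step{Step 2: Compactness.} Suppose the lemma fails for some $\eps$. Then there are counterexamples $F_j,u_j$ with $R=j$ and $\eps'=\eps/j$. After adding constants and passing to a subsequence, $F_j\to F\in\Kcal_\kappa$ and $u_j\rightharpoonup u$ in $W^{1,n}_{\rm loc}(\R^n;\R^n)$. Jacobians converge as distributions along such sequences. So $\det F=0$, $\det\nabla u=\eps\psi$ and $\int|\nabla u-F|^n\dd x\leq c_\kappa$, in contradiction to \eqref{eq:entire}.
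\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Let $A=B_2\setminus\overline{B_1}$, and fix $f_0\in C_c^\infty(B_1)$ with $\int f_0\dd x=1$. Call $g$ admissible if $g\in C_c^\infty(A)$ and $\int g\dd x=0$. Define
\begin{align*}
E(g)&=\inf\Big\{\int_{B_2}|\nabla u|^n\dd x:\ u\in W^{1,n}(B_2;\R^n),\ \det\nabla u=f_0+g\Big\},\\
\Sigma(\eps)&=\sup\{E(g):\ g\text{ admissible},\ |g|\leq\eps\}.
\end{align*}
By the weak continuity of Jacobians, a finite infimum is attained.

\step{Part I: The least energy is unbounded.} We claim that $\Sigma(\eps)=\infty$ for every $\eps>0$. Otherwise, since $\Sigma$ is nondecreasing, there is $\eps_*>0$ with $\eps_*|A|\leq\frac12$ and $E_*:=\Sigma(\eps_*)<\infty$.

\step{Step 1: A set of nondegenerate gradients.} There are $\kappa\geq1$ and $m>0$, depending only on $n$ and $E_*$, such that
\begin{equation}\label{eq:good}
|\{x\in A:\nabla u(x)\in\Kcal_\kappa\}|\geq2m
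\end{equation}
whenever $\int_{B_2}|\nabla u|^n\dd x\leq E_*$ and $\det\nabla u=f_0+g$ for an admissible $g$ with $|g|\leq\eps_*$.

Indeed, normalize $u$ to have zero mean, and take $\zeta\in C_c^\infty(B_2;[0,1])$ with $\zeta=1$ on $B_1$. Integration by parts gives
\[
\frac12\leq\int\zeta\det\nabla u\dd x\leq C\int_A|u|\,|\cof\nabla u|\dd x.
\]
Here $u$ is bounded in $L^{2n}$ and $\cof\nabla u$ in $L^{n/(n-1)}$, in terms of $E_*$. So a measurable set $Y\subset A$ contributes at most $C_*|Y|^{1/(2n)}$ to the last integral, where $C_*=C_*(n,E_*)$. The set $\{|\nabla u|>\kappa\}$ has measure at most $E_*\kappa^{-n}$, and the set $\{|\cof\nabla u|<1/\kappa\}$ contributes at most $C_*/\kappa$. Taking $\kappa$ large yields \eqref{eq:good}.

\step{Step 2: Adding one generation of bumps.} Let $0<\eps\leq\eps_*/2$, and take $R$ and $\eps'$ from Lemma~\ref{lem:bump}. Put $\sigma=(2R)^{-n}$. Enlarging $R$, we may assume that $\sigma|B_1||A|\leq m$.

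Suppose that $g$ is admissible with $|g|\leq2\eps$, and that $|g|\leq\eps'$ on an open set $V\subset A$ with $|A\setminus V|\leq m$. For $r>0$, consider the cubes $Q=x_Q+rQ_R$ with $x_Q\in2Rr\Z^n$ that are contained in $V$, and set
\[
g_r=g+\eps\sum_Q\psi\Big(\frac{\cdot-x_Q}r\Big).
\]
Then $g_r$ is admissible, $|g_r|\leq2\eps$, and $g_r\rightharpoonup g$ weakly$^*$ in $L^\infty$ as $r\to0$. It differs from $g$ only on finitely many closed balls, of total measure at most $\sigma|B_1||A|$. We claim that for some $r$,
\begin{equation}\label{eq:gain}
E(g_r)\geq E(g)+c\,c_\kappa m\sigma.
\end{equation}

Let $u_r$ be minimizers for $E(g_r)\leq E_*$ with zero mean. Along a sequence $r\to0$, they converge weakly to a solution $u$ of $\det\nabla u=f_0+g$ with energy at most $E_*$. The uniform convexity of $|\cdot|^n$ gives
\[
|\nabla u_r|^n\geq|\nabla u|^n+n|\nabla u|^{n-2}\nabla u:(\nabla u_r-\nabla u)+c|\nabla u_r-\nabla u|^n,
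\]
and therefore
\begin{equation}\label{eq:defect}
\liminf_{r\to0}E(g_r)\geq E(g)+c\liminf_{r\to0}\int_{B_2}|\nabla u_r-\nabla u|^n\dd x.
\end{equation}

By \eqref{eq:good}, the set $\Gamma=\{z\in V:\nabla u(z)\in\Kcal_\kappa\}$ has measure at least $m$. For a.e.\ $z\in\Gamma\cap Q$, the matrix $F=\nabla u(z)$ satisfies $|\det F|=|g(z)|\leq\eps'$. Lemma~\ref{lem:bump}, applied to $r^{-1}u_r(x_Q+r\,\cdot)$, shows that
\[
\fint_Q|\nabla u_r(x)-\nabla u(z)|^n\dd x\geq c_\kappa\sigma.
\]
We integrate over $z\in\Gamma\cap Q$ and sum over the cubes:
\[
c_\kappa\sigma\Big|\Gamma\cap\bigcup Q\Big|\leq2^{n-1}\int_{B_2}|\nabla u_r-\nabla u|^n\dd x+2^{n-1}\sum_Q\int_Q\fint_Q|\nabla u(x)-\nabla u(z)|^n\dd x\dd z.
\]
As $r\to0$, the cubes exhaust $V$ in measure, and the last sum tends to zero by the continuity of translations in $L^n$. Together with \eqref{eq:defect}, this proves \eqref{eq:gain}.

\step{Step 3: Accumulation.} Start with any admissible $g$ with $|g|\leq\eps'$, and with $V=A$. Apply Step~2 repeatedly, each time removing the new closed balls from $V$. This is possible at least
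\[
\Big\lfloor\frac m{\sigma|B_1||A|}\Big\rfloor\geq\frac m{2\sigma|B_1||A|}
\]
times. By \eqref{eq:gain}, the total increase of $E$ is at least $\gamma_*=c\,c_\kappa m^2$. The factor $\sigma$ has cancelled, so $\gamma_*$ is independent of $\eps$. Taking the supremum over $g$, we obtain
\[
\Sigma(2\eps)\geq\Sigma(\eps')+\gamma_*\geq\inf_{\tau>0}\Sigma(\tau)+\gamma_*.
\]
As $\eps\to0$, the left-hand side tends to the finite number $\inf_{\tau>0}\Sigma(\tau)$. This contradiction proves the claim.

\step{Part II: Construction of $f$.} Fix $f_1\in C_c^\infty(B_3\setminus\overline{B_2})$ with $\int f_1\dd x=-1$. Choose disjoint balls $x_j+r_jB_3$ that avoid the origin and converge to it. By Part~I, there are admissible $g_j$ with $|g_j|\leq1$ and $E(g_j)\geq2^jr_j^{-n}$. The function
\[
f(x)=\sum_{j\geq1}2^{-j}(f_0+g_j+f_1)\Big(\frac{x-x_j}{r_j}\Big)
\]
is continuous, is smooth away from the origin, and has compact support and zero mean.

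Suppose that $u\in W^{1,n}(U;\R^n)$ solves $\det\nabla u=f$ in a neighbourhood $U$ of the origin. For all large $j$, the map $2^{j/n}r_j^{-1}u(x_j+r_j\,\cdot)$ is a competitor for $E(g_j)$. Hence $\int_{x_j+r_jB_2}|\nabla u|^n\dd x\geq1$ for all large $j$, which is impossible.
\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\begin{proof}[Proof of Lemma~\ref{lem:avg}]
Write $T=T_\ell$ and $T'=(1-\theta)T$. Since $K$ and all the pull-backs $X^*$ are contractions on $L^1(T)$, we may assume by approximation that $f\in C_c^\infty(T)$. We call a quantity polynomial if it is bounded by $\theta^{-C}$, independently of $\ell$. Finitely many times below, $\ell$ is required to exceed a polynomial quantity; this is ensured by the choice of $N_0$.

\step{Step 1: A random curve.} Consider the blocks $I_j=(j/\theta,(j+1)/\theta)$ contained in $(-\ell,\ell)$. Call $t\in I_j$ regular if its distance from the endpoints is at least one. Choose $\sigma_j\in C_c^\infty(I_j;[0,1])$ with $\|\sigma_j\|_{C^3}\leq C$ and $\sigma_j=1$ at the regular points. Let $(\xi_j,\xi_j')$ be independent random vectors with density $\hat\mu$. Put $\beta_j=\beta_\ell(j/\theta)$ and
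\[
Z(t)=\eta\sum_j\beta_j\sigma_j(t)(\xi_j\sin t-\xi_j'\cos t).
\]
Then $\|Z\|_{C^3}\leq C\eta$. Because $\hat\mu$ is radial, $(Z'(t),Z''(t))$ has the law of $\eta\beta_j(\xi_j,\xi_j')$ at each regular $t\in I_j$. We write
\[
Y=y+\chi(y)Z'(t),\qquad V=\partial_tY=\chi(y)Z''(t),\qquad J=1+\nabla\chi(y)\cdot Z'(t),
\]
so that $X^*f=Jf(t,Y)$ and $|V|<1$.

For large $\ell$ and $(t,y)\in T'$, the interval $[t,t+\theta^{-3}]$ is covered by the closures of blocks that lie in $(1-\frac\theta2)(-\ell,\ell)$. If $t\in I_j$, then both amplitudes $\eta\beta_\ell(t)\chi(y)$ and $\eta\beta_j\chi(y)$ are at least $\kappa:=c\theta^{3n+1}$. At regular $t$, the random vector $(Y,V)$ therefore has a density bounded by $C\kappa^{-2d}$. Consequently, every Borel function $p\geq0$ satisfies
\begin{equation}\label{eq:dens}
\Ebb\int_{T'\cap\{t\text{ regular}\}}p(t,Y,V)\dd x\leq C\kappa^{-2d}\int_{\R^n}\int_{|v|<1}p(x,v)\dd v\dd x.
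\end{equation}

\step{Step 2: Frequency splitting.} Set $M=(\kappa^d\theta)^{-2}$ and $\nu=M^3$; both are polynomial. Let $f^\lo$ be a standard mollification of $f$ in $y$ at scale $1/\nu$, and let $f^\hi=f-f^\lo$. With $(\tau,k)$ dual to $(t,y)$,
\begin{equation}\label{eq:split}
|f^\lo|\leq1,\qquad|\nabla_yf^\lo|\leq C\nu,\qquad|\widehat{f^\hi}|\leq C\min\{1,|k|/\nu\}\,|\hat f|.
\end{equation}
At a point of $T'$, the operator $K$ integrates in $y$ against a smooth kernel whose gradient has $L^1$ norm at most $C/\kappa$. Hence
\begin{equation}\label{eq:Khi}
|Kf^\hi|\leq C/(\kappa\nu)\leq C\theta\quad\text{on }T'.
\end{equation}

\step{Step 3: Low frequencies.} The function $h=X^*f^\lo-Kf^\lo$ satisfies $|h|\leq C$ and $|\nabla_yh|\leq C\nu$, and its values on different blocks are independent. At a regular $t\in I_j$, the expectation of $X^*f^\lo$ is given by \eqref{eq:K} with $\beta_j$ in place of $\beta_\ell(t)$. So $|\Ebb h|\leq C\nu/(\theta\ell)\leq C\theta$ there. On $T'$, define
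\[
\bar h(t,y)=\theta^3\int_0^{\theta^{-3}}h(t+s,y)\dd s,\qquad b^\lo(t,y)=-\int_0^{\theta^{-3}}(1-\theta^3s)\,h(t+s,y)\dd s.
\]
Then $\partial_tb^\lo=h-\bar h$. The non-regular points make up a proportion at most $C\theta$ of the interval of integration, so $|\Ebb\bar h|\leq C\theta$. Moreover, $\bar h$ is a sum of at most $C\theta^{-2}$ independent terms of size at most $C\theta^2$, so its variance is at most $C\theta^2$. Thus, on $T'$,
\begin{equation}\label{eq:low}
\Ebb|X^*f^\lo-Kf^\lo-\partial_tb^\lo|\leq C\theta,\qquad|b^\lo|+|\nabla b^\lo|\leq C\theta^{-3}\nu.
\end{equation}

\step{Step 4: High frequencies.} Choose $\pi\in C_c^\infty((-2,2);[0,1])$ with $\pi=1$ on $[-1,1]$. The function $\Pi(s)=(1-\pi(s))/s$ is smooth and bounded, and so is its derivative. For $v\in\R^d$ with $|v|<1$, let $\varsigma=M(\tau+v\cdot k)/|k|$. Define $G(\cdot,v)$ and $A(\cdot,v)$ as the real parts of the inverse Fourier transforms of
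\[
\pi(\varsigma)\,\widehat{f^\hi}\qquad\text{and}\qquad\frac M{i|k|}\,\Pi(\varsigma)\,\widehat{f^\hi},
\]
respectively. By \eqref{eq:split} and the rapid decay of $\hat f$, the function $G$ is continuous and $A$ is of class $C^1$ in $(x,v)$. They satisfy
\[
(\partial_t+v\cdot\nabla_y)A=f^\hi-G.
\]
For fixed $(\tau,k)$ with $k\neq0$, the set $\{|v|<1:|\varsigma|\leq2\}$ has measure at most $C/M$. Let $\|\cdot\|$ denote the norm of $L^2(\R^n\times\{|v|<1\})$, divided by $|T|^{1/2}$. Plancherel's theorem and \eqref{eq:split} give
\[
\|G\|\leq CM^{-1/2},\qquad\|A\|+\|\nabla_vA\|\leq CM^2/\nu=C/M,\qquad\|\nabla_xA\|\leq CM,
\]
where the bound on $\partial_tA$ follows from the equation.

Let $\tilde\sigma:\R\to[0,1]$ be smooth with $|\tilde\sigma'|\leq C$, equal to zero outside the regular points, and equal to one at the points of each block whose distance from its endpoints is at least two. Put $b^\hi=\tilde\sigma(t)\,J\,A(t,Y,V)$. Since $\partial_tY=V$, the chain rule gives at regular $t$
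\[
|\partial_tb^\hi-\tilde\sigma X^*f^\hi|\leq C\big(|G|+|A|+|\nabla_vA|\big),\qquad|b^\hi|+|\nabla b^\hi|\leq C\big(|A|+|\nabla_xA|+|\nabla_vA|\big),
\]
with the right-hand sides evaluated at $(t,Y,V)$. The left-hand sides vanish at all other $t$. The set where $\tilde\sigma\neq1$ occupies a proportion at most $C\theta$ of $T'$, and $|X^*f^\hi|\leq C$. From \eqref{eq:dens} and the Cauchy--Schwarz inequality we conclude that
\begin{equation}\label{eq:high}
\begin{aligned}
\Ebb\int_{T'}|X^*f^\hi-\partial_tb^\hi|\dd x&\leq C\big(\theta+\kappa^{-d}M^{-1/2}\big)|T|\leq C\theta|T|,\\
\Ebb\int_{T'}|b^\hi|^2+|\nabla b^\hi|^2\dd x&\leq C\kappa^{-2d}M^2|T|.
\end{aligned}
\end{equation}

\step{Step 5: Cut-off and truncation.} Let $b_0=b^\lo+b^\hi$. By \eqref{eq:Khi}--\eqref{eq:high} and Markov's inequality, there is a realization of $Z$ for which
\[
\int_{T'}|X^*f-Kf-\partial_tb_0|\dd x\leq C\theta|T|,\qquad\int_{T'}|b_0|^2+|\nabla b_0|^2\dd x\leq B|T|,
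\]
with $B\geq1$ polynomial. Take $\varphi\in C_c^\infty(T';[0,1])$ with $\varphi=1$ on $(1-2\theta)T$, $|\nabla_y\varphi|\leq C/\theta$ and $|\partial_t\varphi|\leq C/(\theta\ell)$. Then $b_1=\varphi b_0$ lies in $W^{1,2}_0(T)$, and
\[
X^*f-Kf-\partial_tb_1=\varphi(X^*f-Kf-\partial_tb_0)+(1-\varphi)(X^*f-Kf)-b_0\,\partial_t\varphi.
\]
For $\ell\geq\theta^{-2}B$, each term on the right has $L^1$ norm at most $C\theta|T|$. Also $\int_T|\nabla b_1|^2\dd x\leq C\theta^{-2}B|T|$.

Finally, let $b$ be the truncation of $b_1$ from Lemma~\ref{lem:trunc} at the polynomial level $\lambda=\theta^{-3}B$. Then
\[
\int_T|\nabla b-\nabla b_1|\dd x\leq\int_{\{b\neq b_1\}}\big(\lambda+|\nabla b_1|\big)\dd x\leq\frac C\lambda\int_T|\nabla b_1|^2\dd x\leq C\theta|T|,
\]
so $Z$ and $b$ have the required properties.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AcF88} E.~Acerbi and N.~Fusco. An approximation lemma for $W^{1,p}$ functions. In \emph{Material instabilities in continuum mechanics}, Oxford Univ. Press, 1988.
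\bibitem{BoB03} J.~Bourgain and H.~Brezis. On the equation $\dv Y=f$ and application to control of phases. \emph{J. Amer. Math. Soc.} 16, 2003.
\bibitem{BuK98} D.~Burago and B.~Kleiner. Separated nets in Euclidean space and Jacobians of biLipschitz maps. \emph{Geom. Funct. Anal.} 8, 1998.
\bibitem{Caf90} L.~A. Caffarelli. Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation. \emph{Ann. of Math.} 131, 1990.
\bibitem{CLMS93} R.~Coifman, P.-L. Lions, Y.~Meyer, and S.~Semmes. Compensated compactness and Hardy spaces. \emph{J. Math. Pures Appl.} 72, 1993.
\bibitem{CoD06} S.~Conti and G.~Dolzmann. Derivation of elastic theories for thin sheets and the constraint of incompressibility. In \emph{Analysis, modeling and simulation of multiscale problems}, Springer, 2006.
\bibitem{CoD09} S.~Conti and G.~Dolzmann. $\Gamma$-convergence for incompressible elastic plates. \emph{Calc. Var. Partial Differential Equations} 34, 2009.
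\bibitem{CoD15} S.~Conti and G.~Dolzmann. On the theory of relaxation in nonlinear elasticity with constraints on the determinant. \emph{Arch. Ration. Mech. Anal.} 217, 2015.
\bibitem{DaM90} B.~Dacorogna and J.~Moser. On a partial differential equation involving the Jacobian determinant. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7, 1990.
\bibitem{DFS13} G.~De~Philippis, A.~Figalli, and O.~Savin. A note on interior $W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation. \emph{Math. Ann.} 357, 2013.
\bibitem{DMS08} L.~Diening, J.~M\'alek, and M.~Steinhauer. On Lipschitz truncations of Sobolev functions (with variable exponent) and their selected applications. \emph{ESAIM Control Optim. Calc. Var.} 14, 2008.
\bibitem{EnK19} D.~Engl and C.~Kreisbeck. Asymptotic variational analysis of incompressible elastic strings. arXiv:1909.07901, 2019.
\bibitem{FiK19} J.~Fischer and O.~Kneuss. Bi-Sobolev solutions to the prescribed Jacobian inequality in the plane with $L^p$ bounds and applications to nonlinear elasticity. \emph{J. Differential Equations} 266, 2019.
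\bibitem{Gal11} G.~P. Galdi. \emph{An introduction to the mathematical theory of the Navier--Stokes equations. Steady-state problems}. Second edition, Springer, 2011.
\bibitem{GLPS88} F.~Golse, P.-L. Lions, B.~Perthame, and R.~Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76, 1988.
\bibitem{GKL21a} A.~Guerra, L.~Koch, and S.~Lindberg. The Dirichlet problem for the Jacobian equation in critical and supercritical Sobolev spaces. \emph{Calc. Var. Partial Differential Equations} 60, 2021.
\bibitem{GKL21b} A.~Guerra, L.~Koch, and S.~Lindberg. Energy minimisers with prescribed Jacobian. \emph{Arch. Ration. Mech. Anal.} 242, 2021.
\bibitem{GKL23} A.~Guerra, L.~Koch, and S.~Lindberg. Nonlinear open mapping principles, with applications to the Jacobian equation and other scale-invariant PDEs. \emph{Adv. Math.} 415, 2023.
\bibitem{Hyt21} T.~P. Hyt\"onen. The $L^p$-to-$L^q$ boundedness of commutators with applications to the Jacobian operator. \emph{J. Math. Pures Appl.} 156, 2021.
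\bibitem{Iwa97} T.~Iwaniec. Nonlinear commutators and Jacobians. \emph{J. Fourier Anal. Appl.} 3, 1997.
\bibitem{KRW15} K.~Koumatos, F.~Rindler, and E.~Wiedemann. Differential inclusions and Young measures involving prescribed Jacobians. \emph{SIAM J. Math. Anal.} 47, 2015.
\bibitem{Lin17} S.~Lindberg. On the Hardy space theory of compensated compactness quantities. \emph{Arch. Ration. Mech. Anal.} 224, 2017.
\bibitem{MaM73} M.~Marcus and V.~J. Mizel. Transformations by functions in Sobolev spaces and lower semicontinuity for parametric variational problems. \emph{Bull. Amer. Math. Soc.} 79, 1973.
\bibitem{McM98} C.~T. McMullen. Lipschitz maps and nets in Euclidean space. \emph{Geom. Funct. Anal.} 8, 1998.
\bibitem{Mos65} J.~Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120, 1965.
\bibitem{NPP26} G.~G. Nair, D.~Padilla-Garza, and M.~Picchi Scardaoni. Nondegenerate gradient Young measures and dimension reduction for nonlinear membranes. arXiv:2609.30411, 2026.
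\bibitem{RiY96} T.~Rivi\`ere and D.~Ye. Resolutions of the prescribed volume form equation. \emph{NoDEA Nonlinear Differential Equations Appl.} 3, 1996.
\bibitem{Sch13} T.~Schmidt. $W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation. \emph{Adv. Math.} 240, 2013.
\bibitem{Wan95} X.-J. Wang. Some counterexamples to the regularity of Monge--Amp\`ere equations. \emph{Proc. Amer. Math. Soc.} 123, 1995.
\bibitem{Ye94} D.~Ye. Prescribing the Jacobian determinant in Sobolev spaces. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11, 1994.
\end{thebibliography}

\end{document}
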